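\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Open problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Gaussian Partitions beyond the Simplex Range:\\
An Asymptotic Resolution of Kelvin's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cP(n,q)$ be the least total Gaussian perimeter of a partition of $\R^n$
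into $q$ sets of equal Gaussian measure.  For $q\leq n+1$, it is attained by the
decision regions of the regular simplex code.  We prove that, with no relation
assumed between $n$ and $q$,
\[
  \cP(n,q)=(1+o(1))\sqrt{2n\,(q^{2/n}-1)}
  \qquad\text{as }\min(n,q)\to\infty.
\]
The method also solves Kelvin's problem to first order in high dimension.  In a
partition of $\R^n$ into cells of unit volume, the average surface area of a
cell is at least $\sqrt2-o(1)$ times that of the ball of unit volume, and the
Voronoi tiling of a random lattice attains this bound.  We further show that the
least surface area of a fundamental domain of $\Z^n$ is
$(2\sqrt2\,\pi+o(1))\sqrt n$, and that the separation modulus of Euclidean space
is $(2/\sqrt\pi+o(1))\sqrt n$.

The lower bounds apply the Gaussian multi-bubble theorem of Milman and Neeman in
small Gaussian windows.  A R\'enyi entropy estimate for the heat flow shows that a
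typical window is shared among many cells.
\end{abstract}

\section{Introduction}

In 1887 Kelvin asked how to divide space into cells of equal volume with the
least interface area \cite{Kelvin}.  Hales solved the planar problem
\cite{Hales}.  In dimension three Kelvin proposed a relaxed lattice Voronoi
tiling, Weaire and Phelan found a better foam \cite{WP}, and the optimum is
unknown.

The Gaussian form of the question is closely tied to signal design.  The
maximum-likelihood decision regions of $q$ equal-energy signals partition $\R^n$
into cones.  When $q\leq n+1$, the regular simplex is optimal in two senses.
Mulgund proved that it maximizes the probability of correct decoding
\cite{Mulgund1}.  Milman and Neeman proved that its decision regions have the
least Gaussian perimeter among all partitions into $q$ sets of equal measure
\cite{MN}.  The sum of their perimeters is
\begin{equation}\label{eq:simplex}
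  \cP(n,q)=\sqrt2\;\E\max_{1\leq i\leq q}Z_i\qquad(q\leq n+1),
\end{equation}
where the $Z_i$ are independent standard Gaussian variables.  This is the same
expected maximum that governs the Simplex Mean Width Conjecture.  Both
optimality theorems stop when the simplex no longer fits in the space.  Yet a
code of positive rate has exponentially many cells, and a foam has infinitely
many.  Mulgund poses this overloaded range as an open problem for decoding
\cite[Section~8]{Mulgund1}.

We settle the isoperimetric problem, to first order, throughout the overloaded
range.  Write $R=n^{-1}\log q$ for the rate.  Then
\begin{equation}\label{eq:intro-main}
  \cP(n,q)=(1+o(1))\sqrt{2n\,(e^{2R}-1)}
  \qquad\text{as }\min(n,q)\to\infty.
\end{equation}
The quantity $e^{2R}-1$ is the signal-to-noise ratio at which the Gaussian
channel has capacity $R$.  As $R\to0$, the formula agrees with
\eqref{eq:simplex}.  As $R\to\infty$, the cells become small and the problem
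becomes Kelvin's.  We show that the least average surface area of a cell in a
unit-volume foam in $\R^n$ is
\begin{equation}\label{eq:intro-kelvin}
  (1+o(1))\,2\sqrt{\pi en}.
\end{equation}
The ball of unit volume has area $(1+o(1))\sqrt{2\pi en}$.  The requirement that
the cells fill space therefore costs exactly a factor $\sqrt2$ in the limit.
Lattice Voronoi tilings attain \eqref{eq:intro-kelvin}, so the kind of solution
Kelvin had in mind is asymptotically optimal.

The same argument determines the leading constants in two further problems: the
cubical foam problem that arose from parallel repetition, and the random
partitioning of Euclidean space into sets of bounded diameter.  All these results
are asymptotic.  They identify no minimizer in a fixed dimension, and we do not
solve the overloaded decoding problem.

\subsection{Proof idea}

Adding unused coordinates changes neither Gaussian measure nor Gaussian
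perimeter.  The multi-bubble theorem therefore gives a lower bound for any number
of cells.  For cells of measures $v_i$, we put it in the form
\begin{equation}\label{eq:intro-window}
  \sum_iP_\gamma(A_i)\geq\sqrt2\,\sum_iv_i\Bigl(\sqrt{2\log(1/v_i)}-4\Bigr).
\end{equation}
A single set of small measure $v$ needs only perimeter about
$v\sqrt{2\log(1/v)}$.  The extra factor in \eqref{eq:intro-window} is the length
of $e_i-e_j$, the difference of two orthogonal signals.

Applied once, \eqref{eq:intro-window} ignores the dimension, and it is far from
sharp at positive rate.  We apply it to a Gaussian window of small variance and
average over the center of the window.  The left-hand side averages to the
perimeter we wish to bound.  On the right, $v_i$ becomes the heat flow of
$\ind_{A_i}$.  It remains to show that this heat flow is small on most of its
mass, which is a statement about one cell at a time.  A lower bound on Shannon
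entropy does not suffice, because the square root is concave.  We use a R\'enyi
entropy of order slightly above one, which controls the lower tail of
$\log(1/v_i)$.  In high dimension there is a range of scales at which the window
is shared among many cells and the entropy still grows at the optimal linear
rate.  At those scales the argument loses nothing to first order.

\subsection{Relation to prior work}

After \cite{Mulgund1}, Mulgund proved stochastic domination by the regular
simplex \cite{Mulgund2}, and Jin, Li, Tan, and Wang proved the spherical cap
conjecture \cite{JLTW}.  These theorems are sharp when the simplex fits in the
ambient space.  They motivate our question, but the exact simplex theorem that we
use is that of \cite{MN}.

For Kelvin's problem, we know of no earlier lower bound in high dimension that
exceeds the isoperimetric bound by a constant factor.  The value
\eqref{eq:intro-kelvin} is suggested by the classical formula for the mean
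surface area of a Poisson--Voronoi cell \cite{Moller}, although those cells have
unequal volumes.

Feige, Kindler, and O'Donnell asked for the least surface area of a body that
tiles $\R^n$ by $\Z^n$ \cite{FKO}.  Building on Raz's counterexample to strong
parallel repetition \cite{Raz}, Kindler, O'Donnell, Rao, and Wigderson obtained
the upper bound $4\pi\sqrt n$ \cite{KORW}; see also Alon and Klartag \cite{AK}.
The isoperimetric lower bound is about $4.13\sqrt n$.  We improve both bounds to
$(2\sqrt2\,\pi+o(1))\sqrt n\approx8.89\sqrt n$.  Charikar, Chekuri, Goel, Guha,
and Plotkin showed that the separation modulus of $\ell_2^n$ has order $\sqrt n$
\cite{CCGGP}, and Naor studied its connection with isoperimetry \cite{Naor}.

Several of our tools are standard.  Differentiating an $L^p$ norm along a
semigroup and applying a logarithmic Sobolev inequality goes back to Gross
\cite{Gross}.  The use of Dirichlet eigenfunctions to build foams comes from
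\cite{KORW,AK}.  We combine it with the Poisson sampling rule whose collision
probability is computed in \cite{MJ,LA}.

\subsection{Organization}

Section~\ref{sec:results} states the results.  Sections~\ref{sec:window}
and~\ref{sec:heat} provide the two ingredients of the lower bounds, and
Section~\ref{sec:constructions} builds the partitions used for the upper bounds.
Section~\ref{sec:proof} proves \eqref{eq:intro-main}, and
Section~\ref{sec:applications} treats the Euclidean problems.
Section~\ref{sec:questions} lists open questions.  The appendix proves an
inequality needed only for cubical foams.

\section{Main results}\label{sec:results}

We write $|A|$ for volume, $\omega_n$ for the volume of the unit ball, and
$\gamma$ for standard Gaussian measure.  The density of
$\mathcal N(0,\sigma^2I_n)$ is $\varphi_\sigma$, and $\varphi=\varphi_1$.
Logarithms are natural.  The De Giorgi perimeter of $A$ is $P(A)$, its perimeter
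inside an open set $D$ is $P(A;D)$, and
$P_\gamma(A)=\int_{\partial^*A}\varphi\,d\mathcal H^{n-1}$.  The last quantity is
infinite if $A$ does not have locally finite perimeter.

Partitions are countable and measurable, and null cells are discarded.  Cells
need not be connected.  We always sum the perimeters of the cells, so each
interface is counted twice.

We use three standard facts about perimeter \cite{Maggi,Galerne}.  It is
subadditive under countable unions.  If the $A_i$ are disjoint and $D$ is an open
Lipschitz domain, then
\begin{equation}\label{eq:restrict}
  \sum_iP(A_i\cap D)\leq\sum_iP(A_i;D)+P(D),
\end{equation}
and likewise for $P_\gamma$.  Finally, if $|A|<\infty$, then
\begin{equation}\label{eq:translate}
  P(A)=\frac1{c_n}\int_{S^{n-1}}\lim_{\epsilon\downarrow0}
       \frac{|A\,\triangle\,(A-\epsilon e)|}{\epsilon}\,de,
  \qquad
  c_n=\int_{S^{n-1}}|e_1|\,de\sim\sqrt{\frac2{\pi n}},
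\end{equation}
where $de$ is the uniform probability measure and $e_1$ is the first coordinate
of $e$.

Let $\cP(n,q)$ be the infimum of $\sum_{i=1}^qP_\gamma(A_i)$ over partitions of
$\R^n$ with $\gamma(A_i)=1/q$.

\begin{theorem}\label{thm:gaussian}
As $\min(n,q)\to\infty$,
\[
  \cP(n,q)=(1+o(1))\sqrt{2n\,(q^{2/n}-1)}.
\]
\end{theorem}

\begin{remark}
The simplex value \eqref{eq:simplex} is $(2+o(1))\sqrt{\log q}$.  By
Theorem~\ref{thm:gaussian}, it remains asymptotically attainable in $\R^n$ if and
only if $\log q=o(n)$.
\end{remark}

\subsection{Kelvin's problem}

Put $Q_L=(-L,L)^n$.  The \emph{area density} of a partition $\{A_i\}$ of $\R^n$ is
\[
  \liminf_{L\to\infty}\frac1{|Q_L|}\sum_iP(A_i;Q_L).
\]
For a lattice tiling by a polytope $V$ of unit volume, it equals $P(V)$.

\begin{theorem}[Kelvin's problem in high dimension]\label{thm:kelvin}
Every partition of $\R^n$ into cells of volume at most one has area density at
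least
\[
  2\sqrt{\pi en}\,\bigl(1-6n^{-1/3}\bigr).
\]
There is an absolute constant $C$ such that, with probability tending to one, the
Voronoi cell $V$ of a Haar-random lattice of covolume one satisfies
\[
  P(V)\leq2\sqrt{\pi en}\,\Bigl(1+C\sqrt{(\log n)/n}\Bigr).
\]
\end{theorem}

The infimum in Kelvin's problem thus has the same asymptotic value whether one
allows arbitrary measurable cells or only lattice translates of one convex
polytope.

\subsection{Cubical foams and random partitions}

A \emph{$\Z^n$-tile} is a set whose integer translates partition $\R^n$.

\begin{theorem}\label{thm:cubical}
For every $n$,
\[
  2\pi\sqrt{2n}\,\bigl(1-8n^{-1/5}\bigr)
  \leq\inf\{P(A):A\text{ is a }\Z^n\text{-tile}\}
  \leq2\pi\sqrt{2n}.
\]
\end{theorem}

Consider random partitions of $\R^n$ into sets of diameter at most one, given by
a jointly measurable labeling $\Pi(\omega,x)\in\mathbb N$.  The \emph{separation
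modulus} $\mathrm{SEP}(\ell_2^n)$ is the infimum of the numbers $\kappa$ for which
some such partition satisfies $\Pp\{\Pi(x)\neq\Pi(y)\}\leq\kappa|x-y|$ for all
$x,y$.

\begin{corollary}\label{cor:sep}
As $n\to\infty$, $\mathrm{SEP}(\ell_2^n)=(2/\sqrt\pi+o(1))\sqrt n$.
\end{corollary}

\section{From simplex decision regions to a bound in one window}
\label{sec:window}

For $b\in\R^q$, the decision regions of $q$ orthogonal signals with unequal
priors have the form
\[
  D_i(b)=\{x:x_i-b_i\geq x_j-b_j\text{ for all }j\leq q\}.
\]
We use the following form of the Gaussian multi-bubble theorem.

\begin{theorem}[Milman--Neeman \cite{MN}]\label{thm:MN}
Let $2\leq q\leq n$, and let $A_1,\ldots,A_q$ be a partition of $\R^n$ with
$\gamma(A_i)=v_i>0$.  There is $b\in\R^q$ with $\gamma(D_i(b))=v_i$ for all $i$,
and
\[
  \sum_iP_\gamma(A_i)\geq\sum_iP_\gamma(D_i(b)).
\]
\end{theorem}

The next lemma has no restriction on the number of cells.

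\begin{lemma}\label{lem:window}
Let $\{A_i\}$ be a partition of $\R^n$ into sets of locally finite perimeter.  Fix
$z\in\R^n$ and $\sigma>0$, and put $u_i=\int_{A_i}\varphi_\sigma(x-z)\,dx$.  Then
\[
  \sum_i\int_{\partial^*A_i}\varphi_\sigma(x-z)\,d\mathcal H^{n-1}(x)
  \geq\frac{\sqrt2}{\sigma}\sum_iu_i\Bigl(\sqrt{2\log(1/u_i)}-4\Bigr).
\]
\end{lemma}

\begin{proof}
By translation and scaling, take $z=0$ and $\sigma=1$.  It suffices to treat
finitely many cells.  Indeed, we may merge all cells after the $N$th, drop the
nonnegative square-root term of the merged cell, and let $N\to\infty$.  The case
of one cell is trivial.  Replacing $A_i$ by $A_i\times\R^q$, we may apply
Theorem~\ref{thm:MN} and assume that $A_i=D_i(b)$.

Let $Z$ be a standard Gaussian vector and $M=\max_{j\leq q}(Z_j-b_j)$.  Adding a
constant to every $b_j$ does not change the cells, so we may assume that $M$ has
median zero.  The facets of $D_i(b)$ have outer normals $(e_j-e_i)/\sqrt2$.  The
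divergence theorem for the field $\varphi e_i$ gives
\[
  P_\gamma(D_i(b))=\sqrt2\,\E\bigl[Z_i\ind_{\{Z\in D_i(b)\}}\bigr].
\]
Since $Z_i=b_i+M$ on $D_i(b)$,
\begin{equation}\label{eq:perimeter-max}
  \sum_iP_\gamma(D_i(b))=\sqrt2\Bigl(\sum_iu_ib_i+\E M\Bigr).
\end{equation}
The variable $M$ is a $1$-Lipschitz function of $Z$, so its variance is at most
one.  Its mean is therefore within one of its median, and $\E M\geq-1$.

Next, $\Pp\{Z_i\leq b_i\}\geq\Pp\{M\leq0\}=1/2$, so $b_i\geq0$.  By independence,
\[
  u_i\geq\Pp\{Z_i>b_i\}\,\Pp\{Z_j\leq b_j\text{ for }j\neq i\}
     \geq\frac{e^{-(b_i+1)^2/2}}{2\sqrt{2\pi}}.
\]
Because $2\log(2\sqrt{2\pi})<4$, this gives $b_i\geq\sqrt{2\log(1/u_i)}-3$.
Substitution in \eqref{eq:perimeter-max} completes the proof.
\end{proof}

\section{Spreading of a cell under the heat flow}\label{sec:heat}

Lemma~\ref{lem:window} is useful when each cell occupies a small fraction of the
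window.  To measure this, let $0<|A|<\infty$, fix $0<\eta\leq1$, and put
$p=1+\eta$.  Define
\begin{equation}\label{eq:h}
  u_t=\ind_A*\varphi_{\sqrt{2t}},\qquad
  N(t)=\int u_t^{\,p},\qquad
  h_A(t)=\frac1\eta\log\frac{|A|}{N(t)}.
\end{equation}
Thus $h_A(t)$ is the increase in R\'enyi entropy of order $p$, and $h_A(0+)=0$.
The function
\[
  w=f^2=u_t^{\,p}/N(t)
\]
is a bounded probability density.  Since $\partial_tu_t=\Delta u_t$, integration
by parts gives
\begin{equation}\label{eq:h-prime}
  h_A'(t)=\frac p{N(t)}\int u_t^{\,p-2}|\nabla u_t|^2
         =\frac4p\int|\nabla f|^2.
\end{equation}

\begin{lemma}\label{lem:heat}
If $|A|\leq v$, then
\[
  h_A(t)\geq\frac n2\log\Bigl(1+\frac{4\pi et}{p\,v^{2/n}}\Bigr)
  \qquad(t>0).
\]
\end{lemma}

\begin{proof}
Let $\mathsf H(w)=\int w\log(1/w)$.  Stam's inequality \cite{Stam} states that
\[
  \int|\nabla f|^2\geq\frac{\pi en}{2}\,e^{-2\mathsf H(w)/n}.
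\]
By Jensen's inequality and the identity $\int u_t=|A|$,
\[
  \mathsf H(w)\leq\frac p\eta\log\int w^{1/p}
  =\frac p\eta\log\bigl(|A|\,N(t)^{-1/p}\bigr)
  =\log|A|+h_A(t).
\]
Hence \eqref{eq:h-prime} yields $(e^{2h_A/n})'\geq4\pi e/(p\,v^{2/n})$.  Integrate
from $t=0$.
\end{proof}

A $\Z^n$-tile spreads faster than its volume alone would force.

\begin{lemma}\label{lem:heat-tile}
If $A$ is a $\Z^n$-tile and $0<\delta<1/3$, then
\[
  h_A(t)\geq n\delta^3
  \qquad\text{at}\qquad
  t=\frac{p\,\delta^3}{4\pi^2(1-3\delta)^2}.
\]
\end{lemma}

\begin{proof}
Let $X$ have density $w$, and write $X=\Theta+K$ with $\Theta\in[0,1)^n$ and
$K\in\Z^n$.  Put $W(x)=\sum_{k\in\Z^n}w(x+k)$.  The tiling property gives $|A|=1$
and $\sum_ku_t(x+k)=1$.  Two applications of Jensen's inequality bound the
conditional Shannon entropy:
\begin{align*}
  H(K\mid\Theta)=\int w\log\frac Ww
  &\leq\frac p\eta\log\int_{\R^n}w^{1/p}W^{\eta/p}\\
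  &=\frac p\eta\log\Bigl(N(t)^{-1/p}\int_{[0,1)^n}W^{\eta/p}\Bigr)
  \leq h_A(t).
\end{align*}
Proposition~\ref{prop:lattice-LSI} in the appendix states that
\[
  (1+\delta)\norm{\nabla f}_2
  \geq\pi\Bigl(\sqrt n-\sqrt{2H(K\mid\Theta)/\delta}\Bigr).
\]
As long as $h_A(t)\leq n\delta^3$, it follows that
$\norm{\nabla f}_2\geq\pi\sqrt n\,(1-3\delta)$.  By \eqref{eq:h-prime}, the
increasing function $h_A$ has slope at least $4\pi^2n(1-3\delta)^2/p$ until it
reaches $n\delta^3$.
\end{proof}

\section{Partitions from random codes}\label{sec:constructions}

\subsection{Decision regions of a spherical code}

\begin{proposition}\label{prop:code}
Let $n\geq4$ and $m\geq3$.  There is a partition of $\R^n$ into $m$ convex cones
$C_i$ such that $\gamma(C_i)\leq4(\log m)/m$ and
\[
  \sum_iP_\gamma(C_i)\leq\frac1{1-2/m}
  \sqrt{2n\Bigl(\frac{n-1}{n-3}\,m^{2/(n-1)}-1\Bigr)}.
\]
\end{proposition}

\begin{proof}
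Let $y_1,\ldots,y_m$ be independent uniform unit vectors, and let $C_i$ be the set
where $\ip{x}{y_i}$ is largest.  For a fixed unit vector $\theta$, the scores
$S_i=\ip{\theta}{y_i}$ are independent, with density $g(s)$ proportional to
$(1-s^2)^{(n-3)/2}$ and distribution function $G$.  Put $S=\max_iS_i$.

The wall between $C_1$ and $C_2$ lies in the zero set of $\ip{x}{y_1-y_2}$.  By
the coarea formula and Fubini's theorem, its expected Gaussian area is
\[
  \int\frac{d\gamma(x)}{|x|}\cdot
  \int_{-1}^1g(s)^2G(s)^{m-2}\,
  \E\bigl[\,|y_1-y_2|\bigm|S_1=S_2=s\bigr]\,ds.
\]
The first factor is at most $(n-2)^{-1/2}$, and the conditional expectation is at
most $\sqrt{2(1-s^2)}$.  Both bounds follow from the Cauchy--Schwarz inequality.
We sum over ordered pairs and integrate by parts, using
$(g\sqrt{1-s^2})'=-(n-2)\,gs/\sqrt{1-s^2}$.  This gives
\begin{align*}
  \E\sum_iP_\gamma(C_i)
  &\leq\sqrt{\frac2{n-2}}\int_{-1}^1(mG^{m-1})'\,g\sqrt{1-s^2}\,ds\\
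  &=\sqrt{2(n-2)}\;\E\frac S{\sqrt{1-S^2}}
  \leq\sqrt{2n\,(\E T-1)},
\end{align*}
where $T=(1-S_+^2)^{-1}$.  For $0\leq s\leq1$, the substitution
$r^2=s^2+(1-s^2)v^2$ in $\int_s^1g(r)\,dr$ shows that
$\Pp\{S_1\geq s\}\leq(1-s^2)^{(n-1)/2}$.  Hence
$\Pp\{T>t\}\leq\min\{1,mt^{-(n-1)/2}\}$, and integration gives
$\E T\leq\frac{n-1}{n-3}m^{2/(n-1)}$.

It remains to bound the measures of the cones.  Take $k$ independent uniform
directions.  Let $U_l$ be the normalized area of the cap centered at the $l$th
direction that has $y_1$ on its boundary.  The $U_l$ are independent and uniform
on $[0,1]$.  If all $k$ directions lie in $C_1$, then the largest cap contains no
other codeword in its interior.  Therefore
\[
  \E\gamma(C_1)^k\leq\E\bigl(1-\max_lU_l\bigr)^{m-1}
  =\frac{k!\,(m-1)!}{(m+k-1)!}\leq\frac{k!}{m^k}.
\]
Thus $\E e^{m\gamma(C_1)/2}\leq2$.  With probability at least $1-2/m$, every cone
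has measure at most $4(\log m)/m$.  Some code in this event satisfies the stated
perimeter bound.
\end{proof}

\subsection{Voronoi cells of a lattice}

We use two facts about a Haar-random lattice $\Lambda\subset\R^n$ of covolume one.
Siegel's formula \cite{Siegel} states that
$\E\sum_{y\in\Lambda\setminus\{0\}}F(y)=\int F$ for measurable $F\geq0$.
Ordentlich, Regev, and Weiss \cite[Theorem~1.2]{ORW} proved that, for absolute
constants $c_1,\ldots,c_4>0$ and $c_3n^2\leq M\leq c_4n^3$, the covering density
of $\Lambda$ by balls exceeds $M$ with probability at most $c_1e^{-c_2M/n^2}$.

\begin{proposition}\label{prop:lattice}
With probability tending to one, the Voronoi cell $V$ of $\Lambda$ satisfies
\[
  P(V)\leq2\sqrt{\pi en}\,\Bigl(1+O\bigl(\sqrt{(\log n)/n}\bigr)\Bigr).
\]
\end{proposition}

\begin{proof}
Let $n$ be large, and define $r$ by $\omega_nr^n=n^3$.  With probability tending
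to one, $V$ lies in the centered ball of radius $r$.  Put
\[
  \epsilon^2=\frac{16\log n}{n-1},\qquad
  \ell=\sqrt{2(1-\epsilon)}\;r.
\]
Let $F_y$ be the area of the facet of $V$ on the bisector of $0$ and
$y\in\Lambda$, with $F_y=0$ if there is no such facet.  Decomposing $V$ into
pyramids gives $\sum_y|y|F_y=2n$.  Hence the facets with $|y|\geq\ell$ have total
area at most $2n/\ell$.

If $V$ lies in the ball of radius $r$, then
$F_y\leq\omega_{n-1}(r^2-|y|^2/4)^{(n-1)/2}$.  For $s\leq\ell$ we have
$s^2(r^2-s^2/4)\leq r^4(1-\epsilon^2)$.  Siegel's formula and the bound
$\omega_{n-1}\leq\sqrt n\,\omega_n$ give
\begin{align*}
  \E\sum_{0<|y|<\ell}\omega_{n-1}\Bigl(r^2-\frac{|y|^2}4\Bigr)^{(n-1)/2}
  &\leq n\,\omega_n\omega_{n-1}\,\ell\,r^{2n-2}e^{-\epsilon^2(n-1)/2}\\
  &\leq\frac{\sqrt2}{r\sqrt n}.
\end{align*}
By Markov's inequality, $P(V)\leq2n/\ell+1/r$ with probability tending to one.
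Finally, $n/r\leq n\,\omega_n^{1/n}\leq\sqrt{2\pi en}$.
\end{proof}

\subsection{Making the measures equal}

\begin{lemma}\label{lem:equalize}
Let $0<\delta\leq1$, and let $\{C_i\}$ be a partition of $\R^n$ with
$\gamma(C_i)\leq\delta/q$.  Then
\[
  \cP(n,q)\leq(1+2\delta)\sum_iP_\gamma(C_i)+2\delta.
\]
\end{lemma}

\begin{proof}
For $x\in C_i$, put
\[
  \Psi(x)=\sum_{j<i}\gamma(C_j)+\gamma\{y\in C_i:y_1\leq x_1\}.
\]
This map sends $\gamma$ to the uniform measure on $\R/\Z$.  Cut that circle into
$q$ equal arcs with a uniformly random offset.  Their preimages have measure
$1/q$.  They are obtained by cutting some of the $C_i$ along a hyperplane
$\{x_1=t\}$ and then merging pieces.

Each $C_i$ is cut at most once, with probability $q\gamma(C_i)\leq\delta$, and the
level $t$ has an absolutely continuous law.  Apply the divergence theorem to
$\varphi e_1$ on $C_i\cap\{x_1<t\}$.  For almost every $t$, it shows that the
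Gaussian area of the cut is at most $P_\gamma(C_i)+\int_{C_i}|x_1|\,d\gamma$.  A
cut adds twice its area to the total perimeter, and merging does not increase the
total.  Averaging over the offset proves the lemma.
\end{proof}

\subsection{A Poisson decoder}

Let $\phi\geq0$ be Lipschitz and compactly supported, with $\norm\phi_2=1$.  Put
$w=\phi^2$.  Let $\xi,\xi'$ be independent copies of $\nabla\log w(X)$, where $X$
has density $w$.  Since $\E\xi=0$ and $\E|\xi|^2=4\norm{\nabla\phi}_2^2$,
\begin{equation}\label{eq:fisher}
  \E|\xi-\xi'|\leq\sqrt8\,\norm{\nabla\phi}_2.
\end{equation}
Let $\{(z_k,T_k)\}$ be a Poisson process of unit intensity on
$\R^n\times(0,\infty)$.  The \emph{winner} at $x$ is the point that maximizes
$w(x-z_k)/T_k$.  Almost surely a maximizer exists for every $x$.  At each fixed
$x$ ties have probability zero, and we break ties in favor of the smaller $T_k$.

\begin{lemma}\label{lem:poisson}
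For all $x,y\in\R^n$,
\[
  \Pp\{x\text{ and }y\text{ have different winners}\}
  \leq\tfrac12\,\E\bigl|\ip{\xi-\xi'}{x-y}\bigr|.
\]
\end{lemma}

\begin{proof}
Put $a(z)=w(x-z)$, $b(z)=w(y-z)$, and
\[
  d(z)=\int|a(z')b(z)-b(z')a(z)|\,dz'.
\]
A point $(z,T)$ with $a(z)b(z)>0$ wins at both $x$ and $y$ when the region
\[
  \bigl\{(z',T'):T'<T\max\{a(z')/a(z),\,b(z')/b(z)\}\bigr\}
\]
contains no Poisson point.  This region has measure $T(a+b+d)/(2ab)$, evaluated at
$z$.  By Mecke's formula, the probability of a common winner is
$\int2ab/(a+b+d)$.  Using $4ab\leq(a+b)^2$, we bound the probability of different
winners by
\[
  \int\frac{(a-b)^2}{2(a+b)}+\frac12\int d
  \leq\int\bigl(\sqrt a-\sqrt b\bigr)^2+\frac12\int d.
\]
Take $y=x+\epsilon e$.  The first term on the right is at most
$\epsilon^2|e|^2\norm{\nabla\phi}_2^2$.  Since $(b-a)/\epsilon$ converges in $L^1$
to $\partial_ew(x-\cdot)$, the second term is
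$\frac\epsilon2\E|\ip{\xi-\xi'}{e}|+o(\epsilon)$.  The error is independent of
$x$.  For general $x$ and $y$, divide the segment between them into equal parts,
use the union bound, and let the number of parts tend to infinity.
\end{proof}

\section{Proof of the Gaussian theorem}\label{sec:proof}

By passing to subsequences, we may assume that $R=n^{-1}\log q$ has a limit in
$[0,\infty]$.  Throughout this section,
\[
  \tau=n^{2/3},\qquad\varphi_0=(2\pi e)^{-n/2}.
\]
We use the fact that a centered sphere has Gaussian area at most one, since this
area is a value of the density of the Gaussian radius.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:gaussian}]
If $R\to0$, Lemma~\ref{lem:window} with $z=0$ and $\sigma=1$ gives
$\cP(n,q)\geq2\sqrt{\log q}-4\sqrt2$, which suffices.  Assume therefore that
$R\geq R_0>0$.

Take a partition into sets of measure $1/q$ and finite Gaussian perimeter.  The
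shell
\[
  \mathcal S=\bigl\{x:\bigl||x|^2-n\bigr|<\tau\bigr\}
\]
has measure $1-o(1)$, and $e^{-\tau}\varphi_0\leq\varphi\leq e^\tau\varphi_0$ on
it.  Intersect every cell with $\mathcal S$, call the resulting sets
$A_1,\ldots,A_q$, and put $A_0=\R^n\setminus\mathcal S$.  By \eqref{eq:restrict},
this increases the total perimeter by at most $4$.  For $i\geq1$,
\begin{equation}\label{eq:volumes}
  |A_i|\leq v:=\frac{e^\tau}{q\varphi_0},
  \qquad v^{2/n}=2\pi e\cdot e^{-2R+2\tau/n}.
\end{equation}

Fix $0<\epsilon<\min\{1,R_0\}$ and define
\[
  s^2=\frac\epsilon{e^{2R}-1}<\frac12,\qquad\rho=\sqrt{1-s^2}.
\]
Let $X,Y$ be standard Gaussian vectors such that, given $Y$, the law of $X$ is
$\mathcal N(\rho Y,s^2I_n)$.  Let $I$ be the index of the cell containing $X$, and
put $u_i(y)=\Pp\{X\in A_i\mid Y=y\}$.  Apply Lemma~\ref{lem:window} with
$z=\rho Y$ and $\sigma=s$.  Since $\E\varphi_s(x-\rho Y)=\varphi(x)$, averaging
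over $Y$ gives
\begin{equation}\label{eq:averaged}
  \sum_{i=0}^qP_\gamma(A_i)
  \geq\frac{\sqrt2}s\Bigl(\E\sqrt{2\log\bigl(1/u_I(Y)\bigr)}-4\Bigr).
\end{equation}

We now compare $u_i$ with the heat flow $U_i=\ind_{A_i}*\varphi_{s/\rho}$.  For
$i\geq1$, Bayes' formula gives
\begin{equation}\label{eq:bayes}
  u_i(y)\varphi(y)=\int_{A_i}\varphi(x)\varphi_s(y-\rho x)\,dx
  \leq e^\tau\varphi_0\,\rho^{-n}U_i(y/\rho).
\end{equation}
Take $\eta=n^{-1/6}$.  Lemma~\ref{lem:heat}, with $2t=s^2/\rho^2$, and
\eqref{eq:volumes} show that $\int U_i^{1+\eta}\leq v\,e^{-\eta h}$, where
\[
  h=\frac n2\log\Bigl(1+\frac{s^2e^{2R-2\tau/n}}{(1+\eta)\rho^2}\Bigr).
\]
By \eqref{eq:bayes},
\[
  \E\bigl[U_I(Y/\rho)^\eta\,\ind_{\{I\geq1\}}\bigr]
  \leq e^\tau\varphi_0\sum_{i=1}^q\int U_i^{1+\eta}
  \leq e^{2\tau-\eta h}.
\]
Hence, with probability $1-o(1)$, both $X$ and $Y$ lie in $\mathcal S$ and
$U_I(Y/\rho)\leq e^{-h+3\tau/\eta}$.  On this event \eqref{eq:bayes} yields
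\[
  \log\frac1{u_I(Y)}\geq h+n\log\rho-\frac{3\tau}\eta-2\tau
  =\frac n2\log(1+\epsilon)-o(n).
\]
Here we used $\rho^2+s^2e^{2R}=1+\epsilon$ and $\tau/\eta=o(n)$.  Substituting in
\eqref{eq:averaged}, we obtain
\[
  \cP(n,q)\geq(1-o(1))\sqrt{\frac{\log(1+\epsilon)}\epsilon}\,
               \sqrt{2n\,(e^{2R}-1)}-4.
\]
Let $n\to\infty$ and then $\epsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:gaussian}]
Suppose first that $R$ is bounded.  Apply Proposition~\ref{prop:code} with
$m=\lceil q\log^2q\rceil$.  Every cone has measure at most $\delta/q$, where
$\delta=O(1/\log q)$.  Moreover,
\[
  \frac{n-1}{n-3}\,m^{2/(n-1)}
  =\exp\Bigl(2R+O\Bigl(\frac{\log\log q}n\Bigr)\Bigr)
  =e^{2R(1+o(1))}.
\]
Lemma~\ref{lem:equalize} gives the required bound.

Suppose next that $R\to\infty$.  Let $V$ satisfy the conclusion of
Proposition~\ref{prop:lattice}, let $D=\{|x|^2<n-\tau\}$, and define
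\[
  a=\Bigl(\frac{e^{-\tau}}{nq\varphi_0}\Bigr)^{1/n}
   =(1+o(1))\sqrt{2\pi e}\;e^{-R}.
\]
Partition the complement of $D$ by the lattice tiling with cell $aV$, and
partition $D$ by the tiling with cell $ae^{-1/2}V$.  Since
$\varphi\leq e^\tau\varphi_0$ outside $D$ and $\varphi\leq e^{n/2}\varphi_0$
everywhere, each piece has Gaussian measure at most $1/(nq)$.  Translate each
tiling uniformly at random modulo its lattice.  By \eqref{eq:restrict}, the
expected total Gaussian perimeter is at most
\[
  \frac{P(V)}a\bigl(1+\sqrt e\,\gamma(D)\bigr)+2
  \leq(1+o(1))\sqrt{2n}\,e^R.
\]
Lemma~\ref{lem:equalize} with $\delta=1/n$ completes the proof.
\end{proof}

\section{Applications to Euclidean foams}\label{sec:applications}

For Lebesgue measure, the center of the window can be averaged over a period.
This gives explicit error terms.

\begin{proposition}\label{prop:periodic}
Let $\Lambda$ be a lattice, and suppose that the sets $A_i+\lambda$, with
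$\lambda\in\Lambda$, partition $\R^n$.  Let $h\geq1$, $\eta=h^{-1/2}$, and $t>0$.
If $h_{A_i}(t)\geq h$ for every $i$, then
\[
  \sum_iP(A_i)\geq\sqrt{\frac{2h}t}\,\Bigl(1-\frac4{\sqrt h}\Bigr)\sum_i|A_i|.
\]
\end{proposition}

\begin{proof}
We may assume that the left-hand side is finite.  Put $\sigma=\sqrt{2t}$ and
$u_i=\ind_{A_i}*\varphi_\sigma$.  Apply Lemma~\ref{lem:window} to the periodic
partition and integrate $z$ over a fundamental domain.  Unfolding the sum over
$\Lambda$ gives
\[
  \sum_iP(A_i)\geq\frac1{\sqrt t}\sum_i
  \int_{\R^n}u_i\Bigl(\sqrt{2\log(1/u_i)}-4\Bigr).
\]
For $y\geq0$,
\[
  \sqrt y\geq\sqrt h-\frac{(h-y)_+}{\sqrt h}\geq\sqrt h-e^{\eta(h-y)}.
\]
Take $y=\log(1/u_i)$.  The hypothesis says that
$e^{\eta h}\int u_i^{1+\eta}\leq|A_i|$, and so
\[
  \int u_i\sqrt{\log(1/u_i)}\geq(\sqrt h-1)\,|A_i|.
\]
The proposition follows because $1+2\sqrt2<4$.
\end{proof}

\subsection{Cells of bounded volume}

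\begin{proof}[Proof of Theorem~\ref{thm:kelvin}]
The upper bound is Proposition~\ref{prop:lattice}.  For the lower bound, put
$k_n=2\sqrt{\pi en}\,(1-6n^{-1/3})$.  We may assume that $k_n>0$.

Let $\{B_i\}$ be any partition of $Q_L$ into sets of volume at most one, and
extend it periodically.  Take
\[
  h=n^{2/3},\qquad\eta=n^{-1/3},\qquad
  t=\frac{1+\eta}{4\pi e}\bigl(e^{2h/n}-1\bigr)
   \leq\frac{(1+\eta)h}{2\pi en}\,e^{2h/n}.
\]
Lemma~\ref{lem:heat} gives $h_{B_i}(t)\geq h$.  By
Proposition~\ref{prop:periodic},
\begin{equation}\label{eq:cube}
  \sum_iP(B_i)
  \geq2\sqrt{\pi en}\;\frac{e^{-\eta}(1-4\eta)}{\sqrt{1+\eta}}\;|Q_L|
  \geq k_n|Q_L|.
\end{equation}
Apply this to $B_i=A_i\cap Q_L$.  By \eqref{eq:restrict},
$\sum_iP(A_i;Q_L)\geq k_n|Q_L|-P(Q_L)$.  Divide by $|Q_L|$ and let $L\to\infty$.
\end{proof}

\subsection{Tiles for the integer lattice}

\begin{proof}[Proof of Theorem~\ref{thm:cubical}]
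For the lower bound, put $\delta=n^{-1/5}$.  We may assume that $\delta<1/8$.
Take $h=n\delta^3=\delta^{-2}$, so that $\eta=\delta$.  Lemma~\ref{lem:heat-tile}
and Proposition~\ref{prop:periodic} give
\[
  P(A)\geq2\pi\sqrt{2n}\;\frac{(1-3\delta)(1-4\delta)}{\sqrt{1+\delta}}
  \geq2\pi\sqrt{2n}\,(1-8\delta).
\]

For the upper bound, fix $0<s<1$.  Let $\phi$ be the normalized function
proportional to $\prod_j\sin(\pi x_j/s)$ on $[0,s]^n$ and zero elsewhere.  Then
$\norm{\nabla\phi}_2=\pi\sqrt n/s$.  Take a unit-intensity Poisson process
$\{(z_k,T_k)\}$ on $[0,1)^n\times(0,\infty)$, and extend it periodically to the
points $(z_k+m,T_k)$ with $m\in\Z^n$.  Let $m(x)$ be the integer shift of the
winner at $x$.  Since $m(x+k)=m(x)+k$ for $k\in\Z^n$, the set $A=\{x:m(x)=0\}$ is
a bounded $\Z^n$-tile.

If $|x-y|<1-s$, all the locations that can win at $x$ or at $y$ lie in one
half-open unit cube.  On such a cube the periodic process is Poisson, so
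Lemma~\ref{lem:poisson} applies.  Points with the same winner have the same shift.
Thus, for a unit vector $e$ and $0<\epsilon<1-s$,
\[
  \E|A\,\triangle\,(A-\epsilon e)|
  =2\int_{[0,1)^n}\Pp\{m(x)\neq m(x+\epsilon e)\}\,dx
  \leq\epsilon\,\E\bigl|\ip{\xi-\xi'}e\bigr|.
\]
Fatou's lemma, \eqref{eq:translate}, and \eqref{eq:fisher} give
\[
  \E P(A)\leq\E|\xi-\xi'|\leq2\pi\sqrt{2n}/s.
\]
Let $s\uparrow1$.
\end{proof}

\subsection{Cells of bounded diameter}

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
Let $\phi$ be the normalized first Dirichlet eigenfunction of the ball of radius
$1/2$.  Then $\norm{\nabla\phi}_2=2j_{n/2-1,1}=(1+o(1))n$, where $j_{\nu,1}$ is the
first positive zero of the Bessel function $J_\nu$.  The points with a given
winner form a set of diameter at most one.  The law of $\xi-\xi'$ is rotation
invariant, so Lemma~\ref{lem:poisson} and \eqref{eq:fisher} give
\[
  \mathrm{SEP}(\ell_2^n)\leq\frac{c_n}2\,\E|\xi-\xi'|
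  \leq(1+o(1))\sqrt2\,nc_n.
\]

Conversely, suppose that $\Pi$ has separation constant $\kappa$, and let $B_i$ be
the intersections of its cells with $Q_L$.  For a unit vector $e$,
\[
  \E\sum_i|B_i\,\triangle\,(B_i-\epsilon e)|
  \leq2\kappa\epsilon|Q_L|+|Q_L\,\triangle\,(Q_L-\epsilon e)|.
\]
By Fatou's lemma and \eqref{eq:translate},
\[
  \E\sum_iP(B_i)\leq\frac{2\kappa}{c_n}\,|Q_L|+P(Q_L).
\]
The isodiametric inequality gives $|B_i|\leq2^{-n}\omega_n$.  After rescaling,
\eqref{eq:cube} shows that $\sum_iP(B_i)\geq2\omega_n^{-1/n}k_n|Q_L|$.  Letting
$L\to\infty$, we obtain
\[
  \kappa\geq c_n\,\omega_n^{-1/n}k_n\geq(1-o(1))\sqrt2\,nc_n.
\]
Since $\sqrt2\,nc_n\sim2\sqrt{n/\pi}$, the two bounds agree.
\end{proof}

\section{Further questions}\label{sec:questions}

Theorem~\ref{thm:kelvin} leaves a relative gap of order $n^{-1/3}$.  Most of it
comes from the choice of window, which must be large enough for
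Lemma~\ref{lem:window} and small enough for the entropy to grow linearly.

\begin{problem}[The second term]
Find the second term in \eqref{eq:intro-kelvin}.  Do curved walls or nonlattice
foams improve on lattice Voronoi tilings at that order?
\end{problem}

Perimeter measures the sensitivity of a partition to infinitesimal noise.  Our
argument has no exact input that applies to noise of fixed strength.

\begin{problem}[Finite noise]
Fix $\sigma>0$.  Among partitions of $\R^n$ into cells of unit volume, determine
the largest probability, as $n\to\infty$, that a uniformly located point stays in
its cell after the addition of $\mathcal N(0,\sigma^2n^{-1}I_n)$ noise.
\end{problem}

\appendix
\section{A Faber--Krahn inequality with an entropy error}

A function supported on a set that meets each coset of $\Z$ at most once has
Dirichlet quotient at least $\pi^2$.  We need a stable version of this fact that
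can be summed over coordinates.

\begin{proposition}\label{prop:lattice-LSI}
Let $f\in H^1(\R^n)$ be smooth and positive, with $\norm f_2=1$.  Let $X$ have
density $f^2$, and write $X=\Theta+K$ with $\Theta\in[0,1)^n$ and $K\in\Z^n$.  For
$0<\delta\leq1$,
\[
  \pi\sqrt n\leq(1+\delta)\norm{\nabla f}_2
  +\pi\sqrt{2H(K\mid\Theta)/\delta}.
\]
\end{proposition}

\begin{proof}
First let $g\in H^1(\R)$ be positive and continuous.  Let $E$ be a measurable set
that contains exactly one maximizer of $g$ from each coset of $\Z$.  Then $|E|=1$.
Put
\[
  D(g)=\int_{\R\setminus E}g^2
      =\int_\R g^2-\int_0^1\max_{k\in\Z}g(\theta+k)^2\,d\theta.
\]
Choose $c>0$ with $|\{g>c\}|\leq1+\delta\leq|\{g\geq c\}|$.  The set
$\{g\geq c\}\setminus E$ has measure at least $\delta$, so $c^2\delta\leq D(g)$.
Therefore
\[
  \norm{\min\{g,c\}}_2^2\leq c^2+D(g)\leq2D(g)/\delta.
\]
The function $(g-c)_+$ vanishes outside a union of intervals, each of length at
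most $1+\delta$.  Wirtinger's inequality gives
$\pi\norm{(g-c)_+}_2\leq(1+\delta)\norm{g'}_2$.  Since $g=(g-c)_++\min\{g,c\}$,
\begin{equation}\label{eq:one-d}
  \pi\norm g_2\leq(1+\delta)\norm{g'}_2+\pi\sqrt{2D(g)/\delta}.
\end{equation}

Apply \eqref{eq:one-d} to the restriction of $f$ to almost every line in each
coordinate direction.  Minkowski's inequality, taken over all these lines, yields
\[
  \pi\sqrt n\leq(1+\delta)\norm{\nabla f}_2
  +\pi\Bigl(\frac2\delta\sum_{j=1}^nD_j\Bigr)^{1/2},
\]
where $D_j$ is the integral of $D$ over the lines in direction $j$.  Write $K_{-j}$
for the coordinates of $K$ other than the $j$th.  Then
\[
  D_j=\E\Bigl[1-\max_k\Pp\{K_j=k\mid\Theta,K_{-j}\}\Bigr]
  \leq H(K_j\mid\Theta,K_{-j}),
\]
because every probability vector $(\alpha_k)$ has entropy at least
$-\log\max_k\alpha_k\geq1-\max_k\alpha_k$.  Conditioning reduces entropy, so the
chain rule gives $\sum_jD_j\leq H(K\mid\Theta)$.
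\end{proof}

\end{document}
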